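\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\sK}{\mathrm{sK}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theoremintro}{Theorem}
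\numberwithin{equation}{section}

\title[Bohr--Sommerfeld fibers and the character variety]
{Bohr--Sommerfeld Fibers of the Hitchin Fibration and Functions on the
Character Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli space of Higgs bundles of rank $n$ and degree $0$ on a closed
Riemann surface is homeomorphic to the $GL_n$ character variety. We show that
the coordinate ring of the character variety has a basis indexed by the
Bohr--Sommerfeld fibers of the Hitchin fibration, that is, by the spectral
curves with integral imaginary periods. Singular, reducible and non-reduced
spectral curves are included, and each occurs exactly once. The basis is
adapted to the growth of functions with respect to the norm of the Higgs field.
Consequently, the dimension of the space of holomorphic functions of bounded
exponential type equals the number of such spectral curves of bounded area.
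\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\M$ be the moduli space of polystable Higgs bundles of rank $n$ and degree
$0$ on a closed Riemann surface $M$ of genus $g\geq2$. In \cite{Fan}, Fan proved
analytically that the singular complex space $\M$ is quasi-projective. He
descended to $\M$ a Hermitian line bundle whose curvature is the K\"ahler form
of the complex structure $I$ and, extending Hausel's construction
\cite{Hausel}, compactified $\M$ by cutting it along a level set of
$\|\Phi\|_{L^2}^2$. The present paper concerns the other complex structure,
$J$, in which $\M$ is the character variety $\X$. There the function
$\|\Phi\|^2_{L^2}$ is a global K\"ahler potential, so the corresponding line
bundle is trivial and its holomorphic sections are functions on $\X$. The
Hitchin fibration is no longer holomorphic, but its fibers are Lagrangian.
Geometric quantization therefore predicts that the functions on $\X$ are
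counted by the Bohr--Sommerfeld fibers. We prove that this prediction holds
exactly, in every rank, with every singular fiber counted once.

Two cases are classical. In rank one, the Laurent monomials on $(\C^*)^{2g}$
correspond to holomorphic $1$-forms with integral imaginary periods. For
$SL_2$, the trace functions of multicurves form a basis \cite{PS}, and
multicurves correspond to Jenkins--Strebel differentials with integral heights
\cite{Strebel,HM}. In higher rank, Fock and Goncharov conjectured that there are
bases indexed by integral tropical points \cite{FG}, and Gaiotto, Moore and
Neitzke related functions on character varieties to cycles on spectral curves
\cite{GMN}. Canonical bases have been constructed for large classes of cluster
varieties \cite{GHKK}, which arise from surfaces with punctures, and Blum and
Liu have constructed valuatively independent bases on affine log Calabi--Yau
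varieties \cite{BL}. For closed surfaces, the recent proof of the geometric
$P=W$ conjecture by Huang and Su \cite{HS} (see also \cite{Trace}) compares the
Hitchin base with the boundary of $\X$ through the growth of regular functions.
We do not use these results. To our knowledge, no correspondence between a
basis of $\sO(\X)$ and spectral curves was known for $n\geq3$. Agreement between
K\"ahler and real quantization has been established in other settings, for
instance for flat $SU(2)$ connections \cite{JW} and toric manifolds
\cite{BFMN}, where the singular fibers can be described explicitly. No such
description is available for the Hitchin fibration.

We now fix the notation. A point of $\M$ is a unitary gauge equivalence class of
solutions of
\begin{equation}
  F_A+[\Phi,\Phi^*]=0,\qquad\db_A\Phi=0
\end{equation}
on a Hermitian vector bundle $E\to M$ of rank $n$ and degree $0$. Put
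$\Psi=\Phi+\Phi^*$. The monodromy of the flat connection $\D=d_A+\Psi$ identifies
$\M$ with
\begin{equation}
  \X=\Hom(\pi_1M,GL_n(\C))/\!/GL_n(\C),\qquad \dim\X=2d,\quad d=n^2(g-1)+1.
\end{equation}
Let $\M^s$ be the stable locus and $dV$ the volume form of the Hitchin metric on
it. \emph{Functions on $\M^s$ are called holomorphic if they are holomorphic for
$J$.} Define $r\colon\M\to\R$ by
\begin{equation}
  r^2=\|\Psi\|_{L^2}^2=2i\int_M\tr(\Phi\wedge\Phi^*).
\end{equation}
The \emph{type} of a holomorphic function $f$ on $\M^s$ is
\begin{equation}
  \tau(f)=\inf\{s\in\R\colon fe^{-sr}\in L^2(\M^s,dV)\}.
\end{equation}
We write $F_\tau$ and $F_{<\tau}$ for the spaces of functions of type $\leq\tau$
and $<\tau$. The functions of finite type are precisely the regular functions on
$\X$ (Lemma~\ref{lem:regular}).

Let $h\colon\M\to\B=\bigoplus_{j=1}^nH^0(M,K_M^j)$ be the Hitchin fibration,
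$S_b\subset T^*M$ the spectral curve of $b\in\B$, and $\lambda$ the tautological
$1$-form on $T^*M$. Scaling the Higgs field gives an action $b\mapsto t\cdot b$
on $\B$. Counting the components of $S_b$ with their multiplicities, set
\begin{equation}
  \|b\|^2=2i\int_{S_b}\lambda\wedge\bar\lambda,
\end{equation}
so that $\|t\cdot b\|=t\|b\|$ for $t>0$. We call $a\in\B$ \emph{integral} if
\begin{equation}\label{eq:BS}
  \int_\gamma2\im\lambda\in\Z\qquad\text{for every piecewise smooth loop
  $\gamma$ in $S_a$}.
\end{equation}
The loop may pass through singular points of $S_a$ and change branches there.
When $S_a$ is smooth, \eqref{eq:BS} is the Bohr--Sommerfeld condition for the
fiber $h^{-1}(a)$ and the primitive $d^c(r^2/2)$ of the K\"ahler form. Let
$\B_\Z$ be the set of integral points. Our main result is the following.

\begin{theoremintro}\label{thm:basis}
  There is a basis $\{\vartheta_a\}_{a\in\B_\Z}$ of the vector space $\sO(\X)$
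  such that every nonzero finite linear combination satisfies
  \begin{equation}
    \tau\Bigl(\sum_a c_a\vartheta_a\Bigr)=\max\{\|a\|\colon c_a\neq0\}.
  \end{equation}
  In particular, for every $\tau\geq0$,
  \begin{equation}
    \dim F_\tau=\#\{a\in\B_\Z\colon\|a\|\leq\tau\}<\infty.
  \end{equation}
\end{theoremintro}

The label $a$ is the direction in which $\vartheta_a$ grows fastest. To make
this precise, call an open subset of $\B\setminus\{0\}$ a \emph{cone} if it is
invariant under $b\mapsto t\cdot b$ for $t>0$. For $b$ outside a fixed
hypersurface containing the discriminant, define the \emph{indicator} of $f$ by
\begin{equation}\label{eq:indicator}
  u_f(b)=\|b\|\inf\Bigl\{s\colon fe^{-sr}\in
  L^2\bigl(h^{-1}(\sC)\cap\{r>R\}\bigr)\text{ for some cone $\sC\ni b$ and some
  $R$}\Bigr\}.
\end{equation}

\begin{theoremintro}\label{thm:peaks}
  Let $f=\sum c_a\vartheta_a$ be a non-constant regular function on $\X$, and
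  let $\tau=\tau(f)$.
  \begin{enumerate}
  \item $u_f$ extends to a plurisubharmonic function on $\B$, and
    $u_f(b)\leq\tau\|b\|$.
  \item If $\|a\|=\tau$, then $u_f(a)=\tau^2$ if and only if $a$ is integral and
    $c_a\neq0$.
  \end{enumerate}
  Therefore, $F_\tau/F_{<\tau}$ is canonically a direct sum of lines, one for
  each integral point of norm $\tau$.
\end{theoremintro}

For example, the trace of any element of $\pi_1M$ attains its maximal growth
along finitely many rays of $\B$, and each of them passes through an integral
point. The functions $\vartheta_a$ themselves are not unique, since one may
rescale them and add terms of smaller type. We make no claim about their
structure constants or their dependence on the complex structure of $M$.

The K\"ahler quantization of $(\M,J)$ at level $k>0$ is the Hilbert space
$\sH_k$ of holomorphic functions in $L^2(\M^s,e^{-kr^2}dV)$. The
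Bohr--Sommerfeld fibers at this level lie over the points $k^{-1}\cdot a$ with
$a\in\B_\Z$. Our last result compares the two directly.

\begin{theoremintro}\label{thm:quantization}
  The functions $\vartheta_a$ span a dense subspace of $\sH_k$ for every $k>0$.
  Moreover, for each $a\in\B_\Z$, the probability measure proportional to
  $|\vartheta_a|^2e^{-kr^2}dV$, pushed forward by $k\cdot h$, converges weakly
  to the Dirac mass at $a$ as $k\to0$.
\end{theoremintro}

The paper is organized as follows. Section~\ref{sec:prelim} compares $r$ with
$\|h\|$ and with algebraic growth on $\X$, and states the results that we quote.
The main one is Mochizuki's theorem that the Hitchin metric is exponentially
close to the semi-flat metric over the smooth spectral curves \cite{Moc2}. We
use no information on the metric near singular fibers.

Section~\ref{sec:base} takes place entirely on the Hitchin base. To any
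$a\neq0$ we attach a pluriharmonic function $P_a$, defined near $a$, by pairing
the real periods of $S_b$ with the imaginary periods of $S_a$. The norm
estimates for degenerating Hodge structures show that $P_a(b)<\|a\|\|b\|$ off
the ray of $a$, however singular $S_a$ is. We then prove a rigidity theorem: a
plurisubharmonic function with integral slopes that touches
$\frac12\|b\|^2+\frac12\|a\|^2$ from below at $a$ must equal $P_a$, and this
forces $a$ to be integral. The reason is that integral slopes degenerate at most
logarithmically along the discriminant, while the slope of
$\frac12\|b\|^2-P_a$ tends to zero polynomially at $a$. An iteration in the
style of De Giorgi turns this discrepancy into exact vanishing. This is why each
singular fiber contributes at most one function.

In Section~\ref{sec:indicator} we show that indicators have integral slopes. In
Section~\ref{sec:basis} we construct $\vartheta_a$. An integral point $a$
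determines a cycle in the smooth part of $S_a^{\red}$. The determinant of the
holonomy of a generalized eigenbundle of $\Phi$ along this cycle has modulus
$e^{P_a}$ and is holomorphic up to an exponentially small error, even on
singular fibers. This function is a variant of the semi-flat coordinates of
\cite{GMN}, and the error estimate is a form of Simpson's main estimate
\cite{Sim90,Moc1}. H\"ormander's method then corrects it to a regular function,
as in Tian's construction of peak sections \cite{Tian}. Finally, we subtract
peaks one at a time to show that the $\vartheta_a$ span.

Throughout, $C$ and $c$ denote large and small positive constants that may
change from line to line. We fix a conformal metric on $M$ and a Hermitian norm
$|\cdot|$ on $\B$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The character variety}
We use the following facts from \cite{Hit1,Cor,Sim94}. The variety $\X$ is
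irreducible, normal and affine, the identification $\M=\X$ is a homeomorphism,
and $\X\setminus\M^s$ is a subvariety of codimension at least $2$. Hence
holomorphic functions on $\M^s$ extend to $\X$. A tangent vector to $\M^s$ has a
harmonic representative $\dot\D=\dot A+\dot\Psi$. Its length is
$\|\dot\D\|_{L^2}$, and $J$ multiplies it by $i$. The holomorphic symplectic form
$\Omega$ for $J$ is algebraic and parallel, and $dV$ is a constant multiple of
$|\Omega^d|^2$. It is also a constant multiple of $|\Omega_I^d|^2$, where the
holomorphic symplectic form $\Omega_I$ for $I$ is multiplied by $t$ under
$\Phi\mapsto t\Phi$. With $dd^c=2i\partial\db$, the K\"ahler form of $J$ is
$\omega=dd^c(r^2/2)$. Since $r=\|\Psi\|_{L^2}$, we have $|dr|\leq1$, and therefore
\begin{equation}\label{eq:rho}
  dd^c\varrho\geq\varrho^{-3}\omega,\qquad\text{where }\varrho=\sqrt{1+r^2}.
\end{equation}
Fix a closed embedding $\iota$ of $\X$ into an affine space by traces of
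elements of $\pi_1M$.

\begin{lemma}\label{lem:growth}\
  \begin{enumerate}
  \item $\sup_M|\Phi|\leq Cr$, and $\|h\|\leq r\leq\|h\|+C$.
  \item $c\log(2+|\iota|)\leq1+r\leq C\log(2+|\iota|)$.
  \item For every nonempty cone $\sC$, the volume of
    $h^{-1}(\sC)\cap\{\|h\|\leq t\}$ is $v_\sC t^{2d}$ with $0<v_\sC<\infty$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The Weitzenb\"ock formula gives
  $\Delta|\Phi|^2\geq c|[\Phi,\Phi^*]|^2-C|\Phi|^2$, where $\Delta$ has positive
  symbol in the convention $\Delta=\partial_1^2+\partial_2^2$. The mean value
  inequality yields $\sup|\Phi|\leq Cr$, and integration yields
  $\|[\Phi,\Phi^*]\|_{L^2}\leq Cr$. If a matrix $\phi$ is upper triangular in a
  unitary basis, the first $l$ diagonal entries of $[\phi,\phi^*]$ sum to
  $\sum_{i\leq l<j}|\phi_{ij}|^2$. Hence its eigenvalues $\lambda_i$ satisfy
  $0\leq|\phi|^2-\sum|\lambda_i|^2\leq C|[\phi,\phi^*]|$. Integrating, we get
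  $0\leq r^2-\|h\|^2\leq Cr$. This proves $(1)$.

  The holonomy of $\D$ along a fixed loop has norm at most $\exp(C\sup|\Phi|)$,
  which gives the first inequality in $(2)$. For the second, fix a finite
  symmetric generating set of $\pi_1M$ and minimize $\sum|\rho(\gamma)|^2$, the
  sum over the generators, among representations $\rho$ above a given point of
  $\X$. The minimum is attained on the closed orbit. It is a semialgebraic
  function on $\X$, and it is locally bounded because the Kempf--Ness set is
  proper over $\X$ \cite{Schwarz}. Thus it grows polynomially in $|\iota|$. So
  the generators move the base point of $GL_n(\C)/U(n)$ by at most
  $C\log(2+|\iota|)$. Geodesic coning over a triangulation of $M$ gives an
  equivariant map with Lipschitz constant at most $C\log(2+|\iota|)$. The
  harmonic map minimizes energy, and its energy is a multiple of $r^2$. This
  proves $(2)$.

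  On a resolution of $\X$, the function $r^2$ is continuous and
  plurisubharmonic. By the Chern--Levine--Nirenberg inequality, compact subsets
  of $\X$ therefore have finite volume. Now $(3)$ follows from $(1)$, $(2)$ and
  the homogeneity of $\Omega_I$.
\end{proof}

\begin{lemma}\label{lem:regular}\
  \begin{enumerate}
  \item A holomorphic function $f$ on $\M^s$ is regular on $\X$ if and only if
    $\tau(f)<\infty$. Each $F_\tau$ is finite-dimensional.
  \item If $f\neq0$ is regular, then
    $\int|f|^{-\epsilon}e^{-Ar}dV<\infty$ for some $\epsilon,A>0$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Regular functions have finite type by Lemma~\ref{lem:growth}. Conversely, let
  $f\in F_\tau$. Choose a finite morphism $\nu\colon\X\to\C^{2d}$ and
  $g_1,\dots,g_m\in\sO(\X)$ forming a basis of $\C(\X)$ over $\C(\C^{2d})$. The
  pullback of the standard holomorphic volume form is a regular function times
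  $\Omega^d$, by normality. Since $r\leq C\log(2+|\nu|)$, the entire functions
  $\Tr_\nu(fg_i)$ are square integrable against $(2+|w|)^{-A}$, where $w$ is the
  coordinate on $\C^{2d}$ and $A$ depends only on $\tau$. Hence they are
  polynomials of bounded degree. As the trace form is nondegenerate, they
  determine $f$, and $f$ is rational. A rational function that is holomorphic on
  a normal variety is regular. This proves $(1)$.

  For $(2)$, take a resolution $Y\to\X$ and a smooth compactification $\bar Y$
  on which the boundary and the divisors of $f$ and $\Omega^d$ have normal
  crossings. The form $\Omega^d$ has no poles on $Y$, since it is locally square
  integrable there. For small $\epsilon$, the measure $|f|^{-\epsilon}dV$ is
  thus locally finite on $Y$. It has poles of finite order along the boundary,
  and these are cancelled by $e^{-Ar}\leq e^A(2+|\iota|)^{-cA}$ when $A$ is large.
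\end{proof}

We will solve $\db$-equations with the following form of H\"ormander's theorem
\cite[Theorem VIII.6.1]{Dem}. It applies to $\M^s$, since a smooth
quasi-projective variety admits a complete K\"ahler metric.

\begin{theorem}\label{thm:hormander}
  Let $(Y,\omega)$ be a K\"ahler manifold with a holomorphic volume form of
  constant length, and suppose that $Y$ admits some complete K\"ahler metric.
  Let $\phi$ be a smooth function with $dd^c\phi\geq\chi\omega$, where $\chi$ is
  continuous and positive. If $v$ is a $\db$-closed $(0,1)$-form, then $\db w=v$
  has a solution with
  $\int|w|^2e^{-\phi}dV\leq C\int\chi^{-1}|v|^2e^{-\phi}dV$, provided that the
  right side is finite. Here $C$ is an absolute constant.
\end{theorem}

\subsection{Spectral curves}\label{sec:spectral}
Choose a non-constant quasi-homogeneous polynomial $\delta$ on $\B$ that vanishes
whenever $S_b$ is singular. Let $\kappa$ be its ordinary degree, and put
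$\B'=\{\delta\neq0\}$. This is the set on which \eqref{eq:indicator} is used.
For $b\in\B'$, the curve $S_b$ is smooth and connected of genus $d$. Let
$\langle\cdot,\cdot\rangle$ be the bilinear cup product pairing on
$H^1(S_b,\C)$, let $\|\cdot\|_b$ be the $L^2$-norm of the harmonic
representative, and let $\nabla$ be the Gauss--Manin connection. Write
\begin{equation}
  \Lambda=[2\lambda|_{S_b}]=x+iy,\qquad x,y\in H^1(S_b,\R),
\end{equation}
so that $\|b\|^2=\langle x,y\rangle$. Let $p_b$ be the characteristic polynomial,
and regard $v\in\B$ as the polynomial $\sum v_jT^{n-j}$. Then $\nabla_v\Lambda$ is
the class of $2\dot\lambda$, where $\dot\lambda=-v(\lambda)/p_b'(\lambda)$, and
$v\mapsto\nabla_v\Lambda$ is an isomorphism from $\B$ onto $H^{1,0}(S_b)$
\cite{Hit2,Freed}. Thus $x$ is a local system of real coordinates on $\B'$. The
special K\"ahler metric $|v|_{\sK}=\|\nabla_vx\|_b$ has a multiple of $\|b\|^2$
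as a potential. If $\beta$ is a flat real class, then $\langle x,\beta\rangle$ is
pluriharmonic, and
\begin{equation}\label{eq:slope}
  |d\langle x,\beta\rangle|_{\sK}=\|\beta\|_b.
\end{equation}
Finally, $\langle\nabla\Lambda,\Lambda\rangle=0$ by type, and hence
\begin{equation}\label{eq:dE}
  d\bigl(\tfrac12\|b\|^2\bigr)=\langle\nabla x,y\rangle.
\end{equation}

\begin{lemma}\label{lem:elementary}\
  \begin{enumerate}
  \item Over bounded subsets of $\B$, we have $|v|\leq C|v|_{\sK}$, and
    $\|b\|^2$ is plurisubharmonic and H\"older continuous with exponent $1/n$.
  \item There are a unit vector $v_0\in\B$ and $c_0>0$ with the following
    property. For every $b\in\B$ and $\rho>0$, there is $s\in[\rho/2,\rho]$ such
    that $|\delta(b+\zeta v_0)|\geq c_0\rho^\kappa$ for all $\zeta\in\C$ with
    $|\zeta|=s$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Lagrange interpolation gives
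  $v(T)=-\sum_i\dot\lambda_i\prod_{j\neq i}(T-\lambda_j)$ over a general point of
  $M$. Integrating over $M$ proves the inequality in $(1)$. The roots of a monic
  polynomial of degree $n$ are $1/n$-H\"older in its coefficients, so $\|b\|^2$
  is H\"older. It is plurisubharmonic on $\B'$, and hence on $\B$. For $(2)$,
  choose $v_0$ at which the top homogeneous part of $\delta$ is nonzero. Then
  $\zeta\mapsto\delta(b+\zeta v_0)$ has degree $\kappa$ and a fixed leading
  coefficient. Choose $s$ at distance at least $\rho/(4\kappa+4)$ from the moduli
  of its roots.
\end{proof}

\subsection{The semi-flat metric}\label{sec:semiflat}
Each point of $\B'$ lies in a cone $\sC\subset\B'$ over which the lattices
$H^1(S_b,\Z)$ are identified and $x$ is a diffeomorphism onto an open cone in
$H^1(S_b,\R)$. A Higgs bundle over $b\in\sC$ is a line bundle on $S_b$. It differs
from the line bundle given by a Hitchin section by a flat unitary line bundle,
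which is a point $\theta$ of $H^1(S_b,\R)/2\pi H^1(S_b,\Z)$. Hence $x+i\theta$
identifies $h^{-1}(\sC)$ with a tube domain in the complex torus
\begin{equation}
  H^1(S_b,\C)/2\pi iH^1(S_b,\Z)\cong(\C^*)^{2d}.
\end{equation}
Let $J_0$ be the complex structure of this torus. Its characters are
\begin{equation}
  \zeta^\beta=\exp\langle x+i\theta,\beta\rangle,\qquad\beta\in H^1(S_b,\Z).
\end{equation}
The semi-flat metric is $g_0=\|\nabla x\|_b^2+\|\nabla\theta\|_b^2$. It is
hyperk\"ahler, it has the same complex structure $I$ and the same form $\Omega_I$
as the Hitchin metric $g_H$, and its complex structure corresponding to $J$ is
$J_0$ \cite{Freed,GMN,Moc2}. After shrinking $\sC$, it is uniformly equivalent to
a Euclidean metric in $(x,\theta)$, because $S_{t\cdot b}\cong S_b$.

\begin{theorem}[Mochizuki \cite{Moc2}]\label{thm:mochizuki}
  For every compact subset $K$ of $h^{-1}(\B')$, there are $C,c>0$ such that
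  $|g_H-g_0|_{g_0}\leq Ce^{-ct}$ at $(E,t\Phi)$ for all $(E,\Phi)\in K$ and
  $t\geq1$.
\end{theorem}

The K\"ahler forms of $(g_H,J)$ and $(g_0,J_0)$ are the same real component of
$\Omega_I$. Therefore, after shrinking $\sC$,
\begin{equation}\label{eq:J}
  |J-J_0|\leq Ce^{-cr}\qquad\text{on }h^{-1}(\sC)\cap\{\|h\|\geq1\}.
\end{equation}

\section{The Hitchin base near an arbitrary point}\label{sec:base}

In this section, $a\in\B\setminus\{0\}$ is fixed, and $S_a$ may be singular or
non-reduced. We let $U$ be a small ball around $a$ and put $U'=U\cap\B'$, which is
connected. Rescaling $\delta$, we assume that $L=\log(1/|\delta|)\geq1$ on $U$.

\subsection{Transporting periods}\label{sec:transport}
The projection $S_a^{\red}\to M$ is a covering outside a finite subset of $M$.
Around each point of this subset, choose a coordinate disc $\{|z|\leq3\rho_0\}$.
We take the discs disjoint, and so small that each connected component of
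$S_a^{\red}$ over a disc is contractible and has exactly one point over the
center. On such a component, $2\lambda=dG$ for a continuous function $G$ vanishing
at that point, and $|G|\leq C|z|$. For $\rho\leq\rho_0$, let $\chi_\rho$ be a
cutoff function on $M$ that is $1$ for $|z|\leq\rho$, is supported in
$|z|\leq2\rho$, and has $|d\chi_\rho|\leq C/\rho$. Then
\begin{equation}
  \lambda_\rho=2\lambda-d(\chi_\rho G)
\end{equation}
is a closed form on $S_a^{\red}$. It vanishes over the discs $|z|\leq\rho$, it has
the same periods as $2\lambda$, and it is bounded independently of $\rho$ in the
metric of $M$.

Let $\sN\subset T^*M$ be a thin fiberwise neighborhood of $S_a$. We may assume
that $S_b\subset\sN$ for $b\in U$. Away from the discs $|z|\leq\rho_0/2$, taking
the nearest point of $S_a$ in the same fiber defines a holomorphic map
$q\colon\sN\to S_a^{\red}$. The form $\tilde\lambda=q^*\lambda_{\rho_0}$, extended
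by zero, is closed on $\sN$. Its restrictions to the curves $S_b$ define a flat
section
\begin{equation}
  \Lambda^a=x^a+iy^a,\qquad x^a,y^a\in H^1(S_b,\R),\quad b\in U'.
\end{equation}
For $b\in U$, set
\begin{equation}
  P_a(b)=\int_{S_b}2\re\lambda\wedge\im\tilde\lambda,\qquad
  \psi(b)=\int_{S_b}2\lambda\wedge\tilde\lambda.
\end{equation}
Both can be written as integrals over $S_a^{\red}$, with $\lambda$ replaced by its
sum over the fibers of $q|_{S_b}$. This sum is holomorphic in $b$. Hence $\psi$ is
holomorphic and $P_a$ is pluriharmonic on $U$. On $U'$, we have
$P_a=\langle x,y^a\rangle$ and $\psi=\langle\Lambda,\Lambda^a\rangle$. By Stokes'
theorem on the normalizations of the components of $S_a$,
\begin{equation}
  P_a(a)=\langle x^a,y^a\rangle=\|a\|^2,\qquad\psi(a)=0.
\end{equation}
Moreover, $P_a(t\cdot b)=tP_a(b)$ for $b$ near $a$ and $t$ near $1$, so $P_a$
extends by homogeneity to a cone containing $a$.

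\begin{lemma}\label{lem:integral}
  If $y^a\in H^1(S_b,\Z)$ for some $b\in U'$, then $a$ is integral.
\end{lemma}
\begin{proof}
  Since $U'$ is connected, $y^a$ is integral for every $b\in U'$. Write
  $S_a=\sum m_iS_i$ with distinct irreducible $S_i$. Replace $m_iS_i$ by the union
  of $S_i$ and $m_i-1$ of its translates by small general holomorphic $1$-forms.
  This gives $a'\in U$ such that $S_{a'}$ is reduced and contains $S_a^{\red}$.
  Choose small Milnor balls in $\sN$ around the singular points of $S_{a'}$, and
  take $b\in U'$ close to $a'$. Outside the balls, $S_b$ is a small perturbation
  of $S_{a'}$. Inside each ball, it is the Milnor fiber of a reduced plane curve
  singularity, which is connected. Therefore, every loop $\gamma$ in $S_a$ is
  homotopic in $\sN$ to a loop $\gamma'$ in $S_b$, and
  $\int_\gamma2\im\lambda=\int_{\gamma'}\im\tilde\lambda\in\Z$.
\end{proof}

\subsection{Strict convexity}
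Define
\begin{equation}
  D(b)=\tfrac12\|b\|^2-P_a(b)+\tfrac12\|a\|^2,\qquad\sigma=\Lambda-\Lambda^a.
\end{equation}
The function $D$ is H\"older continuous with exponent $1/n$, and $D(a)=0$. Using
\eqref{eq:dE} and $\langle\nabla\Lambda,\Lambda\rangle=0$, we find on $U'$ that
\begin{equation}\label{eq:D}
  dD=\langle\nabla x,\im\sigma\rangle,\qquad
  2D=\langle\re\sigma,\im\sigma\rangle-\im\psi,\qquad
  d\psi=-\langle\nabla\sigma,\sigma\rangle.
\end{equation}

\begin{proposition}\label{prop:estimates}
  If $U$ is sufficiently small, there are $\alpha,N,K_0>0$ such that:
  \begin{enumerate}
  \item $\|\sigma\|_b\leq C|b-a|^\alpha$ for $b\in U'$.
  \item $\|\beta-y^a\|_b\geq cL^{-N}$ for $b\in U'$ and every
    $\beta\in H^1(S_b,\Z)$ other than $y^a$.
  \item $D(b)\geq c|b-a|^{K_0}$ for $b\in U$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Put $\epsilon=|b-a|^{1/n}$. Every point of $S_b$ is within $C\epsilon$ of $S_a$
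  in its fiber. In the coordinate discs, distinct sheets of $S_a^{\red}$ are at
  least $c|z|^l$ apart for some $l\geq1$. Hence, if $\rho$ is a large multiple of
  $\epsilon^{1/l}$, the nearest point map $q$ is defined on $S_b$ away from the
  discs $|z|\leq\rho/2$. The form $q^*\lambda_\rho$ differs from $\tilde\lambda$
  on $S_b$ by the differential of $q^*((\chi_{\rho_0}-\chi_\rho)G)$. So
  $2\lambda-q^*\lambda_\rho$ represents $\sigma$. In the metric of $M$, this form
  is $O(1)$ over the discs $|z|\leq2\rho$ and $O(\epsilon)$ elsewhere. Its
  $L^2$-norm is therefore $O(\rho+\epsilon)$, which proves $(1)$.

  For the other statements, we apply resolution of singularities and the
  monodromy theorem. After blowing up and taking roots of local coordinates, we
  obtain finitely many holomorphic charts $\varphi$ from a polydisc with
  coordinates $w_1,\dots,w_d$ to $U$, with $\varphi(0)=a$, such that the images of
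  smaller polydiscs cover a neighborhood of $a$. In each chart, $\delta$ is a
  monomial times a unit, $|b-a|$ is comparable to the modulus of a monomial $w^e$,
  and the monodromy of $H^1(S_b,\Z)$ is unipotent. In a frame of Deligne's
  canonical extension,
  \begin{equation}
    \nabla=d+\sum_jN_j\frac{dw_j}{w_j}
  \end{equation}
  with constant nilpotent matrices $N_j$. We use two standard estimates, which
  follow from the distance decreasing property of the period map
  \cite{Schmid,CKS}. They hold uniformly on the smaller polydiscs, for some $N$.
  \begin{itemize}
  \item[(a)] The Hodge norm agrees up to a factor $CL^N$ with the Euclidean norm
    in the canonical frame. The same holds for a flat integral frame on the
    region $|\arg w_j|\leq\pi$.
  \item[(b)] The Hodge operator norm of $N_j$ tends to $0$ as $w_j\to0$.
  \end{itemize}
  In a flat integral frame, $y^a$ is a constant vector. It has positive distance
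  from the lattice points other than itself. Thus (a) implies $(2)$.

  By $(1)$ and (a), the components of $\sigma$ in the canonical frame extend
  holomorphically to the polydisc and vanish on $\{w_j=0\}$ whenever $e_j>0$.
  Further blow-ups preserve all the properties above, so we may assume that
  \begin{equation}
    \sigma=w^m\sigma_0,\qquad\psi=w^{m'}\psi_0,
  \end{equation}
  where $\sigma_0$ is nowhere zero, and $\psi_0$ is a unit or identically zero. If
  $e_j>0$, then $m_j>0$, and also $m'_j>0$ unless $\psi\equiv0$.

  We claim that $m_j=0$ if $e_j=0$. Indeed, in that case $\varphi$ is not constant
  on $\{w_j=0\}$. Choose $i\neq j$ and a general point of this divisor at which
  $\partial_i\varphi\neq0$. If $m_j>0$, then (a) shows that
  $\|\nabla_{\partial_i}\sigma\|_b\to0$ as we approach this point. But
  $\nabla\sigma=\nabla\Lambda$, so this contradicts
  Lemma~\ref{lem:elementary}(1). The claim and (a) give
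  \begin{equation}\label{eq:sigmalower}
    \|\sigma\|_b\geq cL^{-N}|b-a|^{K_1}
  \end{equation}
  for some $K_1$.

  Now fix $K>0$, and let $b\to a$ inside the region
  $R_K=\{|\delta(b)|\geq|b-a|^K\}$. Among the indices with $e_i>0$, choose $i$
  for which $|w_i|$ is smallest. Then $w_i\to0$ and $L\leq C_K\log(1/|w_i|)$. By
  (a) and (b),
  \begin{equation}
    \eta:=\nabla_{w_i\partial_i}\sigma
    =m_i\sigma+N_i\sigma+w^mw_i\partial_i\sigma_0=m_i\sigma+o(\|\sigma\|_b).
  \end{equation}
  Since $\eta$ has type $(1,0)$, we have
  $\langle\re\eta,\im\eta\rangle=\frac12\|\eta\|_b^2$. It follows that
  \begin{equation}
    \langle\re\sigma,\im\sigma\rangle=\bigl(\tfrac12+o(1)\bigr)\|\sigma\|_b^2.
  \end{equation}
  On the other hand, $\langle\sigma,\sigma\rangle=0$, so \eqref{eq:D} gives
  $w_i\partial_i\psi=-\langle\eta,\sigma\rangle=o(\|\sigma\|_b^2)$. Since
  $w_i\partial_i\psi=(m_i'+o(1))\psi$, we get $\psi=o(\|\sigma\|_b^2)$. Therefore
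  $D=(\frac14+o(1))\|\sigma\|_b^2$. By \eqref{eq:sigmalower}, with $K_0=2K_1+1$,
  \begin{equation}
    D(b)\geq|b-a|^{K_0}\qquad\text{for $b\in R_K$ sufficiently close to $a$}.
  \end{equation}
  The exponent $K_0$ does not depend on $K$.

  Finally, put $K'=n(K_0+1)$ and $K=\kappa K'+1$. Let $b$ be any point close to
  $a$. By Lemma~\ref{lem:elementary}(2), there is $b'$ with
  $|b'-b|\leq|b-a|^{K'}$ and $|\delta(b')|\geq c_0|b-a|^{\kappa K'}$. Then
  $b'\in R_K$, and $|D(b)-D(b')|\leq C|b-a|^{K_0+1}$ by H\"older continuity. This
  proves $(3)$.
\end{proof}

On the sphere $\|b\|=\|a\|$, we have $D=\|a\|^2-P_a$. Homogeneity gives the
following.

\begin{corollary}\label{cor:strict}
  On a cone containing $a$, we have $P_a(b)\leq\|a\|\|b\|$, with equality only on
  the ray $\{t\cdot a\colon t>0\}$.
\end{corollary}

\subsection{Rigidity}
We say that a function on an open subset of $\B'$ has \emph{integral slopes} if
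it is locally of the form $\max_{\beta\in I}\langle x,\beta\rangle$, where $I$ is
a finite nonempty subset of $H^1(S_b,\Z)$.

\begin{theorem}\label{thm:rigidity}
  Let $u$ be a bounded plurisubharmonic function on $U$ with integral slopes on
  $U'$. Suppose that $u(b)\leq\frac12\|b\|^2+\frac12\|a\|^2$, with equality at
  $b=a$. Then $u=P_a$ near $a$, and $a$ is integral.
\end{theorem}
\begin{proof}
  Put $w=u-P_a$ and $w_+=\max(w,0)$. These are plurisubharmonic, $w\leq D$, and
  $w(a)=0$. On $U'$, the function $w$ is locally a finite maximum of functions
  $\langle x,\beta-y^a\rangle$. At a point where $w>0$, every function attaining
  the maximum has $\beta\neq y^a$. By \eqref{eq:slope}, \eqref{eq:D} and
  Proposition~\ref{prop:estimates}, there is $\alpha'>0$ such that
  \begin{equation}\label{eq:twoslopes}
    |dw|_{\sK}\geq cL^{-N}\quad\text{a.e. on }\{w>0\},\qquad
    |dD|_{\sK}\leq CD^{\alpha'}.
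  \end{equation}

  Let $\mu$ be the special K\"ahler volume on $U'$. It has a H\"older continuous
  potential on $\B$. By the theorem of Dinh, Nguyen and Sibony \cite{DNS}, for
  such a Monge--Amp\`ere measure and any plurisubharmonic function $\phi$, the
  function $e^{-c\phi}$ is locally integrable for small $c$. Hence every power of
  $L$ is $\mu$-integrable. Moreover, $-\log L$ is plurisubharmonic, with
  $dd^c(-\log L)=L^{-2}dL\wedge d^cL$ on $U'$. The Chern--Levine--Nirenberg
  inequality \cite[\S III.3]{Dem} then shows that
  $\int L^{-2}|dL|_{\sK}^2d\mu<\infty$. (We shrink $U$ for both statements.)
  Consequently, cutoff functions $\chi_j$ that are rescaled functions of $L$,
  equal to $1$ on $\{L\leq j\}$ and $0$ on $\{L\geq2j\}$, satisfy
  $\int|d\chi_j|_{\sK}^2d\mu\to0$.

  Let $V(\epsilon)=\mu(\{w>0,\ D<\epsilon\})$. For small $\epsilon$, the set
  $\{D\leq2\epsilon\}$ is compact in $U$ by Proposition~\ref{prop:estimates}(3).
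  Let $\chi$ be a function of $D$ that is $1$ for $D\leq\epsilon$ and $0$ for
  $D\geq2\epsilon$, with $|d\chi|\leq C|dD|/\epsilon$. The function $w_+$ is
  nonnegative, locally Lipschitz and subharmonic on $U'$. We apply the
  Caccioppoli inequality with the cutoff $\chi\chi_j$ and let $j\to\infty$. Since
  $w_+\leq2\epsilon$ on the support of $\chi$, \eqref{eq:twoslopes} gives
  \begin{equation}
    \int_{\{w>0,\,D<\epsilon\}}L^{-2N}d\mu
    \leq C\int w_+^2|d\chi|_{\sK}^2d\mu\leq C\epsilon^{2\alpha'}V(2\epsilon).
  \end{equation}
  All powers of $L$ are integrable, so H\"older's inequality implies that
  \begin{equation}
    V(\epsilon)\leq C_p\bigl(\epsilon^{2\alpha'}V(2\epsilon)\bigr)^p
    \qquad\text{for every }p\in(0,1).
  \end{equation}
  If $V(\epsilon)=O(\epsilon^s)$, then taking $p$ close to $1$ gives
  $V(\epsilon)=O(\epsilon^{s+\alpha'})$. Starting from $s=0$, we conclude that
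  $V(\epsilon)=O(\epsilon^s)$ for every $s$.

  Let $B_\rho$ be the ball of radius $\rho$ around $a$. It is contained in
  $\{D<C\rho^{1/n}\}$, and Lebesgue measure is at most $C\mu$ by
  Lemma~\ref{lem:elementary}(1). The sub-mean value inequality for the bounded
  function $w_+$ therefore yields
  \begin{equation}\label{eq:flat}
    \sup_{B_\rho}w_+=O(\rho^s)\qquad\text{for every }s.
  \end{equation}

  We claim that, for small $\rho$, we have $w\leq0$ on
  $B_{2\rho}\cap\{|\delta|\geq c_0\rho^\kappa\}$. Suppose that $w(b)>0$ at a point
  of this set. On a closed ball $B$ of radius $c\rho^\kappa$ around $b$, we have
  $|\delta|\geq c_0\rho^\kappa/2$. By Proposition~\ref{prop:estimates}(2) and
  Lemma~\ref{lem:elementary}(1), the Euclidean gradient of each function
  $\langle x,\beta-y^a\rangle$ with $\beta\neq y^a$ has length at least
  $s_0=c(\log(1/\rho))^{-N}$ on $B$. Let $b'$ maximize
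  $w-\frac{s_0}2|\cdot-b|$ on $B$. Then $w(b')>0$, so one of these functions
  touches $w$ from below at $b'$. Hence $b'$ cannot be an interior point of $B$.
  Thus $w(b')\geq cs_0\rho^\kappa$, which contradicts \eqref{eq:flat} for small
  $\rho$.

  By Lemma~\ref{lem:elementary}(2), each point of $B_\rho$ is the center of a
  complex disc whose boundary lies in the set considered in the claim. Hence
  $w\leq0$ on $B_\rho$. Since $w(a)=0$, the maximum principle shows that $w=0$ on
  $B_\rho$. On some open subset of $B_\rho\cap U'$, we therefore have
  $\langle x,\beta\rangle=\langle x,y^a\rangle$ for an integral class $\beta$.
  Then $\beta=y^a$, and $a$ is integral by Lemma~\ref{lem:integral}.
\end{proof}

\section{Indicators}\label{sec:indicator}

Formula~\eqref{eq:indicator} makes sense for any measurable function defined for
large $r$ over a cone in $\B'$. The result is upper semicontinuous and
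homogeneous, and
\begin{equation}\label{eq:ultra}
  u_{f+f'}(b)\leq\max(u_f(b),u_{f'}(b)),\qquad
  \text{with equality if }u_f(b)\neq u_{f'}(b).
\end{equation}
By Parseval's identity on the fibers of $h$, the indicator of a finite sum
$\sum c_\beta\zeta^\beta$ is $\max_{c_\beta\neq0}\langle x,\beta\rangle$.

\begin{proposition}\label{prop:laurent}
  Let $f\neq0$ be a regular function on $\X$. Then $|u_f(b)|\leq C\|b\|$ on
  $\B'$. For each $b_0\in\B'$, there is a nonzero finite sum
  $f_0=\sum_{\beta\in I}c_\beta\zeta^\beta$, with $c_\beta\neq0$, such that
  \begin{equation}
    \langle x(b_0),\beta\rangle=u_f(b_0)\quad\text{for all }\beta\in I,\qquad
    u_{f-f_0}(b_0)<u_f(b_0).
  \end{equation}
  In particular, $u_f=\max_{\beta\in I}\langle x,\beta\rangle$ near $b_0$.
\end{proposition}
\begin{proof}
  Clearly $u_f(b)\leq\tau(f)\|b\|$. For the lower bound, take $\epsilon$ and $A$
  from Lemma~\ref{lem:regular}(2), and put $G=|f|e^{Ar/\epsilon}$. Then
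  $G^{-\epsilon}$ is integrable and $G^2+G^{-\epsilon}\geq1$. The set
  $h^{-1}(\sC)\cap\{r>R\}$ has infinite volume, so $G$ is not square integrable on
  it. Hence $u_f(b)\geq-A\|b\|/\epsilon$.

  Assume that $\|b_0\|=1$, and put $s=u_f(b_0)$ and $x_0=x(b_0)$. We work in the
  coordinates of Section~\ref{sec:semiflat} and write $\beta(x)$ for
  $\langle x,\beta\rangle$. Choose a linear function $\ell$ with $\ell(x_0)=1$. By
  Lemma~\ref{lem:growth}(1), the ratio $r/\ell$ is as close to $1$ as we wish far
  out in a narrow cone around $x_0$. By \eqref{eq:J}, there is $c_1>0$ with
  $|J-J_0|\leq Ce^{-8c_1\ell}$ on such a cone. Let $\db_0$ be the Cauchy--Riemann
  operator of $J_0$. Since $f$ is holomorphic,
  \begin{equation}\label{eq:beltrami}
    |\db_0f|\leq Ce^{-8c_1\ell}|df|.
  \end{equation}
  For a cutoff $\chi$ supported in a Euclidean unit ball, the $L^2$-norms of
  $d(\chi f)$ and $\db_0(\chi f)$ are proportional. Together with
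  \eqref{eq:beltrami}, this shows that for large $\ell$ the $L^2$-norm of $df$ on
  a ball of radius $1/2$ is at most $C$ times that of $f$ on the concentric unit
  ball. Therefore, there are a narrow open convex cone $W\ni x_0$ and $R>0$ such
  that, on the tube $T=\{x\in W,\ \ell(x)>R\}$,
  \begin{equation}
    fe^{-(s+c_1)\ell}\in L^2(T),\qquad(\db_0f)e^{-(s-7c_1)\ell}\in L^2(T).
  \end{equation}

  The tube $T$ has convex base, so it is Stein for $J_0$. We apply
  Theorem~\ref{thm:hormander} to it, with the flat metric and the weight
  $2(s-7c_1)\ell+2\epsilon'\sqrt{1+|x|^2}$ for small $\epsilon'>0$. The Hessian of
  the weight is at least $2\epsilon'(1+|x|^2)^{-3/2}$. We obtain $v$ with
  $\db_0v=\db_0f$ and $ve^{-(s-6c_1)\ell}\in L^2(T)$. Then $f-v$ is holomorphic for
  $J_0$, and so has a Laurent expansion $\sum c_\beta\zeta^\beta$ on $T$.

  Since $(f-v)e^{-(s+c_1)\ell}\in L^2(T)$, Parseval's identity shows that
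  $\beta\leq(s+c_1)\ell$ on $W$ whenever $c_\beta\neq0$. As $x_0$ is an interior
  point of $W$, only finitely many of these $\beta$ satisfy
  $\beta(x_0)\geq s-2c_1$. Let $f_1$ be the sum of the corresponding terms. All
  the other exponents satisfy $\beta\leq(s-c_1)\ell$ on the cone $W'$ generated by
  $\frac23x_0+\frac13(W\cap\{\ell=1\})$. Fix $x_1\in W$ with $\ell(x_1)>R$. For
  $x\in x_1+W'$, the sum of $|c_\beta|^2e^{2\beta(x)}$ over these other exponents
  is at most $Ce^{2(s-c_1)\ell(x)}$. The set $x_1+W'$ contains the far part of a
  cone around $x_0$. Hence $u_{f-f_1}(b_0)\leq s-c_1$, and \eqref{eq:ultra} gives
  $u_{f_1}(b_0)=s$. Take for $f_0$ the sum of the terms of $f_1$ with
  $\beta(x_0)=s$. The last statement follows from \eqref{eq:ultra} and the upper
  semicontinuity of $u_{f-f_0}$.
\end{proof}

Thus $u_f$ has integral slopes on $\B'$. It is therefore plurisubharmonic on
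$\B'$, and it is bounded on bounded sets. By the removable singularity theorem,
\begin{equation}
  u_f(a)=\limsup_{\B'\ni b\to a}u_f(b)
\end{equation}
defines a plurisubharmonic extension to $\B$. The extension is homogeneous,
vanishes at $0$, and still satisfies the inequality in \eqref{eq:ultra}. For
$f=0$, we put $u_f=-\infty$.

\section{The basis}\label{sec:basis}

\subsection{Almost holomorphic units}

\begin{proposition}\label{prop:unit}
  Let $a\neq0$ be integral. There are a cone $\sC\ni a$, a number $R>0$, and a
  smooth function $X_a\colon\M^s\cap h^{-1}(\sC)\cap\{r>R\}\to\C^*$ such that
  \begin{equation}
    \log|X_a|=P_a\circ h,\qquad|d\log X_a|\leq C,\qquad
    |\db\log X_a|\leq Ce^{-cr}.
  \end{equation}
\end{proposition}
\begin{proof}
  We use the notation of Section~\ref{sec:transport}. Since $a$ is integral,
  $\im\lambda_{\rho_0}=d\Theta$ for a map $\Theta\colon S_a^{\red}\to\R/\Z$. This
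  map is constant on each component over the discs $|z|\leq\rho_0$, and smooth
  elsewhere. Choose a closed interval of regular values of $\Theta$ that avoids
  these constants, and a smooth function $\chi\geq0$ of integral $1$ supported in
  its interior. The level sets $\gamma_s=\Theta^{-1}(s)$ over this interval are
  finite unions of smooth loops, disjoint from the parts of $S_a^{\red}$ over the
  discs. Put $\beta=\Theta^*(\chi(s)\,ds)$, and orient $\gamma_s$ so that
  \begin{equation}
    \int_{S_a^{\red}}\xi\wedge\beta=\int\chi(s)\Bigl(\int_{\gamma_s}\xi\Bigr)ds
  \end{equation}
  for every $1$-form $\xi$. The map $\Theta\circ q$ extends to $\sN$ so as to be
  locally constant over the discs. Hence $q^*\beta-\im\tilde\lambda$ is exact on
  $\sN$, and
  \begin{equation}\label{eq:Pbeta}
    P_a(b)=\int_{S_b}2\re\lambda\wedge q^*\beta.
  \end{equation}

  Let $(A,\Phi)$ be a solution with $h=t\cdot b$, where $b\in U$, $\|b\|=\|a\|$
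  and $t$ is large. Then $t$ is comparable to $r$, and $|\Phi|\leq Ct$. For a point
  $p\in S_a^{\red}$ near the support of $\beta$, let $F_p$ be the sum of the
  generalized eigenspaces of $\Phi/t$ for the eigenvalues that $q$ sends to $p$.
  These spaces form a holomorphic $\Phi$-invariant subbundle $F$ of the pullback
  of $E$. Let $\Pi$ be the orthogonal projection onto $F$. We first show that
  \begin{equation}\label{eq:decouple}
    \|\D\Pi\|_{L^2(\operatorname{supp}\beta)}\leq Ce^{-ct}.
  \end{equation}

  Work on a small fixed coordinate disc, and write $\Phi=\phi\,dz$. Let $\varpi$
  be the spectral projection of $\phi$ onto $F$. The matrix $\phi/t$ is bounded,
  and its eigenvalues on $F$ are uniformly separated from the others. Hence
  $\varpi$ is bounded. With respect to $F\oplus F^\perp$,
  \begin{equation}
    \phi=\begin{pmatrix}\phi_1&Q\\0&\phi_2\end{pmatrix},\qquad
    \varpi=\begin{pmatrix}1&Y\\0&0\end{pmatrix},\qquad Q=\phi_1Y-Y\phi_2,
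  \end{equation}
  where the last equation expresses $[\phi,\varpi]=0$. The separation of the
  eigenvalues gives $ct|Y|\leq|Q|\leq Ct|Y|$. The lower left block of
  $[\phi^*,\varpi]$ is $Q^*$. Since $\db_A\varpi=0$ and $[\phi,\varpi]=0$,
  Hitchin's equation implies
  \begin{equation}
    \partial_z\partial_{\bar z}|Y|^2=\partial_z\partial_{\bar z}|\varpi|^2
    =|\nabla^A_z\varpi|^2+|[\phi^*,\varpi]|^2\geq|\nabla^A_z\varpi|^2+ct^2|Y|^2.
  \end{equation}
  As $Y$ is bounded, comparison with a sum of hyperbolic cosines gives
  $|Y|\leq Ce^{-ct}$ on a smaller disc. Integrating the same inequality against a
  cutoff function gives $\|d_A\varpi\|_{L^2}\leq Ce^{-ct}$ on a still smaller
  disc. Now $\Pi$ is a smooth unitarily equivariant function of $\varpi$, so
  $|d_A\Pi|\leq C|d_A\varpi|$. Also $|[\Psi,\Pi]|\leq C|Q|$. This proves
  \eqref{eq:decouple}.

  The connection $\Pi\D\Pi$ on $F$ induces a connection on $\det F$. Let
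  $H_s\in\C^*$ be the inverse of its holonomy along $\gamma_s$. Choose $\log H_s$
  continuously in $s$, and define
  \begin{equation}
    X_a=\exp\int\chi(s)\log H_s\,ds.
  \end{equation}
  This does not depend on the choice of logarithm, and it is invariant under
  unitary gauge transformations. Since $\Pi d_A\Pi$ is unitary,
  \begin{equation}
    \log|X_a|=\int\tr(\Pi\Psi)\wedge\beta=\int2\re\tr(\Phi|_F)\wedge\beta.
  \end{equation}
  By \eqref{eq:Pbeta}, this is $tP_a(b)=P_a\circ h$.

  Finally, consider a path of solutions whose derivative $\dot\D$ is harmonic. The
  derivative of $\log H_s$ is the integral along $\gamma_s$ of the mixed component
  of the curvature of $\det F$. The formula for the curvature of a subbundle
  therefore gives
  \begin{equation}
    d\log X_a(\dot\D)=\int\tr(\Pi\dot\D)\wedge\beta
    +\int\tr\bigl(\Pi[\dot\Pi,\D\Pi]\bigr)\wedge\beta.
  \end{equation}
  The first term is complex linear in $\dot\D$ and is at most
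  $C\|\dot\D\|_{L^2}$. The projection $\Pi$ is a smooth function of $\phi/t$, so
  $|\dot\Pi|\leq C|\dot\Phi|/t$ pointwise. By \eqref{eq:decouple}, the second term
  is at most $Ce^{-ct}\|\dot\D\|_{L^2}$. Both estimates follow.
\end{proof}

\subsection{Peak functions}
Put $\vartheta_0=1$. The remaining basis elements are given by the next result.

\begin{proposition}\label{prop:peak}
  For every integral $a\neq0$, there is a regular function $\vartheta_a$ on $\X$
  such that:
  \begin{enumerate}
  \item $\tau(\vartheta_a)\leq\|a\|$.
  \item $u_{\vartheta_a}=P_a$ near $a$.
  \item $u_{\vartheta_a}(b)<\|a\|\|b\|$ for every $b\neq0$ outside the ray of $a$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Choose a cone $\sC_1\ni a$ whose closure in $\B\setminus\{0\}$ lies in the cones
  of Corollary~\ref{cor:strict} and Proposition~\ref{prop:unit}. Choose
  $\epsilon\in(0,\|a\|/3)$, smaller than the exponent $c$ in
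  Proposition~\ref{prop:unit}, such that $P_a(b)\leq(\|a\|-3\epsilon)\|b\|$ on the
  boundary of $\sC_1$. On $h^{-1}(\sC_1)$, put
  \begin{equation}
    \chi=\chi_1\Bigl(\frac{P_a\circ h}{r}\Bigr)\chi_2(r).
  \end{equation}
  Here $\chi_1$ is $0$ below $\|a\|-2\epsilon$ and $1$ above $\|a\|-\epsilon$,
  while $\chi_2$ is $0$ below $R+1$ and $1$ above $R+2$. Since $r\geq\|h\|$, the
  function $\chi$ extends smoothly by zero to $\M^s$. It equals $1$ for large $r$
  over a smaller cone around $a$. Moreover, $|d\chi|\leq C$, because $dr$ and
  $d(P_a\circ h)$ are bounded.

  We have $|X_a|\leq e^{\|a\|r}$ on the support of $\chi$, and
  $|X_a|\leq Ce^{(\|a\|-\epsilon)r}$ on the support of $d\chi$. Hence
  \begin{equation}
    |\db(\chi X_a)|\leq Ce^{(\|a\|-\epsilon)r}.
  \end{equation}
  Put $s=\|a\|-\epsilon/2$. By \eqref{eq:rho} and Lemma~\ref{lem:growth}(3),
  Theorem~\ref{thm:hormander} applies on $\M^s$ with the weight $2s\varrho$. It
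  gives a function $w_a$ such that
  \begin{equation}\label{eq:theta}
    \vartheta_a=\chi X_a-w_a\ \text{ is holomorphic},\qquad
    w_ae^{-sr}\in L^2(\M^s),\qquad 0<s<\|a\|.
  \end{equation}
  Then $(1)$ holds, and $\vartheta_a$ is regular by Lemma~\ref{lem:regular}. On
  $\B'$, the indicator of $w_a$ is at most $s\|b\|$. That of $\chi X_a$ is at most
  $P_a$ on the closure of $\sC_1$, is $-\infty$ elsewhere, and equals $P_a$ near
  $a$. Now $(2)$ and $(3)$ follow from \eqref{eq:ultra} and
  Corollary~\ref{cor:strict}.
\end{proof}

\subsection{Completeness}
For a regular function $f\neq0$, put
\begin{equation}
  T(f)=\max_{b\neq0}\frac{u_f(b)}{\|b\|}\leq\tau(f).
\end{equation}
The maximum exists by upper semicontinuity and homogeneity. If $T(f)>0$, we call
$a$ a \emph{peak} of $f$ if $\|a\|=T(f)$ and $u_f(a)=T(f)^2$.

\begin{lemma}\label{lem:subtract}
  Let $a$ be a peak of $f$. Then $a$ is integral, and there is a constant $c_a$
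  such that $u_{f-c_a\vartheta_a}(a)<\|a\|^2$.
\end{lemma}
\begin{proof}
  We have $u_f(b)\leq\|a\|\|b\|\leq\frac12\|b\|^2+\frac12\|a\|^2$, with equality at
  $a$. By Theorem~\ref{thm:rigidity}, $a$ is integral and $u_f=P_a$ on a ball $B$
  around $a$. We may assume that also $u_{\vartheta_a}=P_a$ on $B$.

  Let $b\in B\cap\B'$. In Proposition~\ref{prop:laurent}, the sets $I$ for $f$ and
  for $\vartheta_a$ at $b$ must both equal $\{y^a\}$. Hence there is a constant
  $c(b)$ with $u_{f-c(b)\vartheta_a}(b)<P_a(b)$, and it is unique by
  \eqref{eq:ultra}. By upper semicontinuity, $c(b)$ is locally constant. Since
  $B\cap\B'$ is connected, it is a constant $c_a$.

  Put $f'=f-c_a\vartheta_a$. Then $u_{f'}(b)\leq\|a\|\|b\|$ on $\B$. If
  $u_{f'}(a)=\|a\|^2$, Theorem~\ref{thm:rigidity} would give $u_{f'}=P_a$ near $a$.
  This is impossible, since $u_{f'}<P_a$ on $B\cap\B'$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:basis} and~\ref{thm:peaks}]
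  First consider a finite sum $f=\sum c_a\vartheta_a$ in which some $a\neq0$ has
  $c_a\neq0$, and put $\tau=\max\{\|a\|\colon c_a\neq0\}$. Suppose that
  $\|a\|=\tau$ and $c_a\neq0$. For every other point $a'$ occurring in the sum,
  Proposition~\ref{prop:peak} gives $u_{\vartheta_{a'}}(a)<\tau^2$. By upper
  semicontinuity and \eqref{eq:ultra}, $u_f=P_a$ near $a$. In particular, $f\neq0$
  and $u_f(a)=\tau^2$. At all other points $b$ with $\|b\|=\tau$, we have
  $u_f(b)<\tau^2$. Since $\tau(f)\leq\tau$, it follows that $T(f)=\tau(f)=\tau$,
  and that the peaks of $f$ are the points $a$ of norm $\tau$ with $c_a\neq0$.
  Nonzero constants have type $0$ by Lemma~\ref{lem:growth}(3).

  Thus the functions $\vartheta_a$ are linearly independent. Since each $F_\tau$
  is finite-dimensional, there are only finitely many integral points with
  $\|a\|\leq\tau$.

  It remains to show that the $\vartheta_a$ span $\sO(\X)$. Let $f\neq0$ be
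  regular. We use induction on the number of nonzero integral points of norm at
  most $T(f)$. Suppose first that $T(f)\leq0$. A plurisubharmonic function on $\B$
  that is bounded above is constant, so $u_f\equiv0$. By
  Proposition~\ref{prop:laurent}, there are $b\in\B'$ and a constant $c$ with
  $u_{f-c}(b)<0$. But $u_{f-c}\leq0$ everywhere. If $f-c$ were nonzero, the same
  reasoning would give $u_{f-c}\equiv0$. Hence $f$ is constant.

  Now suppose that $\tau=T(f)>0$. By Lemma~\ref{lem:subtract}, the peaks of $f$
  are integral, and so they are finite in number. Put
  $f'=f-\sum c_a\vartheta_a$, where $a$ ranges over the peaks and $c_a$ is given by
  that lemma. By Proposition~\ref{prop:peak}(3) and \eqref{eq:ultra},
  $u_{f'}<\tau^2$ on the whole sphere $\|b\|=\tau$. Therefore either $f'=0$ or
  $T(f')<\tau$. Since $\tau$ is the norm of an integral point, the induction
  hypothesis applies to $f'$. This proves Theorem~\ref{thm:basis}, and statements
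  $(1)$ and $(2)$ of Theorem~\ref{thm:peaks}.

  Finally, the line in $F_\tau/F_{<\tau}$ spanned by $\vartheta_a$ consists of zero
  and the classes of the functions whose only peak is $a$. It therefore does not
  depend on any choices.
\end{proof}

\subsection{The K\"ahler quantization}

\begin{proof}[Proof of Theorem~\ref{thm:quantization}]
  Regular functions lie in $\sH_k$ by Lemma~\ref{lem:growth}. Let $f\in\sH_k$. For
  large $R$, choose a smooth convex increasing function $\phi_R$ on $[1,\infty)$
  such that $\phi_R(s)=ks^2$ for $s\leq2R$, $\phi_R(s)\leq ks^2$ everywhere, and
  $\phi_R$ is affine for large $s$. By \eqref{eq:rho}, $\phi_R(\varrho)$ is strictly
  plurisubharmonic, and its $dd^c$ is $2k\omega$ on $\{\varrho\leq2R\}$. Let
  $\chi_R$ be a function of $\varrho$ that is $1$ for $\varrho\leq R$, is supported
  in $\{\varrho<2R\}$, and has $|d\chi_R|\leq C/R$. Theorem~\ref{thm:hormander}
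  gives $w_R$ with $\db w_R=f\db\chi_R$ and
  \begin{equation}
    \int|w_R|^2e^{-k\varrho^2}dV\leq\int|w_R|^2e^{-\phi_R(\varrho)}dV
    \leq\frac{C}{kR^2}\int|f|^2e^{-k\varrho^2}dV.
  \end{equation}
  The holomorphic function $\chi_Rf-w_R$ has finite type, so it is a finite linear
  combination of the $\vartheta_a$. It converges to $f$ in $\sH_k$ as
  $R\to\infty$. This proves the first statement.

  For $a=0$, the second statement follows from Lemma~\ref{lem:growth}. Let
  $a\neq0$, and use the decomposition \eqref{eq:theta}. Since
  $2sr-kr^2\leq s^2/k$,
  \begin{equation}\label{eq:error}
    \int|w_a|^2e^{-kr^2}dV\leq Ce^{s^2/k},\qquad s^2<\|a\|^2.
  \end{equation}
  Put $b=k\cdot h$. By Lemma~\ref{lem:growth}(1),
  \begin{equation}
    |\chi X_a|^2e^{-kr^2}\leq\exp\frac{2P_a(b)-\|b\|^2}{k}
  \end{equation}
  on the support of $\chi$. For $b$ near $a$ and small $k$, the reverse inequality
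  holds up to a constant factor. By Corollary~\ref{cor:strict}, the function
  $2P_a(b)-\|b\|^2$ on the closure of $\sC_1$ is at most $2\|a\|\|b\|-\|b\|^2$, and
  it attains its maximum $\|a\|^2$ only at $b=a$. The pushforward of $dV$ by
  $k\cdot h$ is $k^{-2d}h_*dV$, and $h_*dV$ is positive on open sets. Hence the
  total mass of $|\chi X_a|^2e^{-kr^2}dV$ is $\exp((\|a\|^2+o(1))/k)$, while its mass
  over the complement of any neighborhood of $a$ is at most
  $C\exp((\|a\|^2-c)/k)$. Together with \eqref{eq:error}, this completes the proof.
\end{proof}

\end{document}
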